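\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\vf}{\mathbf{v}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\gf}{\mathbf{g}}
\newcommand{\Sf}{\mathbf{S}}
\newcommand{\eps}{\varepsilon}

\title[First singularities of energy critical wave equations]{Stability of ODE blowup at the first singularity for energy critical wave equations without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing energy critical wave equation in every dimension $d\geq 3$, in the energy topology and without symmetry. We show that a perturbation of size $\delta$ of the ODE blowup converges to the ODE profile at each of its first singular points, with Strichartz bounds of order $\delta$. At arbitrary points it stays within $C\delta\sqrt{\log(1/\delta)}$ of the profile up to the first blowup time, and this bound is sharp. As a consequence, the data that lead to ODE blowup form a nonempty open subset of $\dot H^1\times L^2(\R^d)$.
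\end{abstract}
\maketitle

\section{Introduction}
This paper is about singularities of real-valued solutions of
\begin{equation}\label{eq:nlw}
\begin{cases}
\Box u:=(\partial_t^2-\Delta)u=F(u):=|u|^{\frac{4}{d-2}}u\\
u[0]=(f,g)
\end{cases}
\end{equation}
in dimension $d\geq3$, where $u[t]=(u(t,.),\partial_tu(t,.))$. With $\beta:=\frac{d-2}{2}$, the scaling $u\mapsto\lambda^\beta u(\lambda t,\lambda x)$ preserves both the equation and the norm of $\dot H^1\times L^2(\R^d)$. The simplest singular solution is the ODE blowup
\[
u^T(t):=c_d(T-t)^{-\beta},\qquad c_d:=\Big(\frac{d(d-2)}4\Big)^{\frac{d-2}4}.
\]
Wallauch \cite[Theorem 1.2]{Wal23} proved that it is stable under small perturbations in $H^1\times L^2$, provided that these are radial and $3\leq d\leq 6$. We remove both restrictions.

Without symmetry, one has to decide where to place the vertex of the lightcone in which $u$ is compared with $u^T$. Data in $H^1_{\mathrm{loc}}\times L^2_{\mathrm{loc}}(\R^d)$ determine a maximal solution on a set $\{0\leq t<\T(x)\}$, where $\T$ is $1$-Lipschitz or identically $\infty$ (Lemma \ref{lem:max}). The first singularities occur at the minima of $\T$, and these turn out to be the right vertices. We write
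\[
\|(f,g)\|_{x_0,\varrho}^2:=\int_{\B_\varrho(x_0)}\big(|\nabla f|^2+\varrho^{-2}f^2+g^2\big)dx,\qquad
\Gamma_{T,x_0}:=\{0\leq t<T,\ |x-x_0|<T-t\}.
\]
Note that $\|u^T[t]\|_{x_0,T-t}$ does not depend on $t$. A pair $(p,q)$ is \emph{admissible} if $2\leq p\leq\infty$, $q<\infty$ and $\frac1p+\frac dq=\frac d2-1$. The implicit constants in the following theorem depend only on $d$ and $(p,q)$.

\begin{thm}\label{thm:main}
For every $d\geq3$ there is a $\delta_0>0$ with the following property. Let $0<\delta\leq\delta_0$ and $x_0\in\R^d$, and let $u$ be the maximal solution for data $(f,g)\in H^1_{\mathrm{loc}}\times L^2_{\mathrm{loc}}(\R^d)$ with
\begin{equation}\label{eq:hyp}
\|(f,g)-u^1[0]\|_{H^1\times L^2(\B_5(x_0))}\leq\delta.
\end{equation}
Put $T:=\T(x_0)$ and $T_*:=\inf_{\B_2(x_0)}\T$. Then $|T-1|\lesssim\delta$, and the following holds.
\begin{enumerate}
\item[(i)] If $T=T_*$, then for every admissible pair and every $K>0$,
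\begin{gather}
\sup_{0\leq t<T}\|u[t]-u^T[t]\|_{x_0,T-t}+\|u-u^T\|_{L^p_tL^q_x(\Gamma_{T,x_0})}\lesssim\delta,\label{eq:stab}\\
\lim_{t\to T}\|u[t]-u^T[t]\|_{x_0,K(T-t)}=0.\label{eq:conv}
\end{gather}
The same is true if $T=\sup_{\B_2(x_0)}\T$, or if the data are even about $x_0$.
\item[(ii)] Without any assumption on $x_0$,
\[
\sup_{0\leq t<T_*}\|u[t]-u^T[t]\|_{x_0,T-t}\lesssim\delta\sqrt{\log(1/\delta)}.
\]
\item[(iii)] The bound in \textup{(ii)} is sharp. For every $0<\delta\leq\delta_0$ there are smooth data with $\|(f,g)-u^1[0]\|_{H^1\times L^2(\R^d)}\leq\delta$ and a time $t<\inf_{\R^d}\T$ such that
\[
\|\nabla u(t,.)\|_{L^2(\B_{\T(0)-t})}\gtrsim\delta\sqrt{\log(1/\delta)}.
\]
\end{enumerate}
\end{thm}

Some comments are in order.
\begin{itemize}
\item For $d\geq4$, estimate \eqref{eq:stab} contains
\[
\int_0^T\|u(t,.)-u^T(t)\|^2_{L^{\frac{2d}{d-3}}(\B_{T-t}(x_0))}\,dt\lesssim\delta^2,
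\]
which is the conclusion of \cite[Theorem 1.2]{Wal23}. Radial data on a ball have even extensions, so for $d\geq4$ that theorem is a special case. For $d=3$ we omit the pair $(2,\infty)$, for which the Strichartz estimate already fails for nonradial free waves \cite{KM93}.
\item If the perturbation is small in $H^1\times L^2(\R^d)$, then $\T(x)\to1$ as $|x|\to\infty$. Hence $\T$ attains its infimum or its supremum, and there is always a vertex $(T,x_0)$ at which \eqref{eq:stab} and \eqref{eq:conv} hold.
\item No Lorentz boost appears in (i). Some condition on $x_0$ is therefore necessary, as the solutions $c_d(1-|a|^2)^{\beta/2}(1-t+a\cdot x)^{-\beta}$ show. Theorem \ref{thm:tilt} characterises, in terms of $\T$, the points at which \eqref{eq:stab} holds in the $L^2_t$ sense.
\end{itemize}

Our second result concerns large data of finite energy. For data in $\dot H^1\times L^2(\R^d)$ with $\T\not\equiv\infty$, the function $\T$ attains its minimum $T_+$, the blowup time, on a compact set $\Sigma$. We say that the data \emph{lead to ODE blowup} if, at every $x_0\in\Sigma$, one of $u$ and $-u$ satisfies \eqref{eq:conv} with $T=T_+$ for all $K$.

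\begin{thm}\label{thm:open}
Let $d\geq3$. The set $\mathcal O$ of data that lead to ODE blowup is open in $\dot H^1\times L^2(\R^d)$, and $T_+$ is continuous on $\mathcal O$. If $\zeta\in C_c^\infty(\R^d,[0,1])$ equals $1$ near the origin, then $\zeta(./\lambda)u^1[0]\in\mathcal O$ for all large $\lambda$.
\end{thm}

Let us also say what is not proved here.
\begin{itemize}
\item The set $\mathcal O$ does not contain all blowup data, since type II blowup exists \cite{KST09}. The numerical study \cite{BCT04} suggests that ODE blowup is generic. Theorem \ref{thm:open} gives the openness in this conjecture, but not the density.
\item After the first blowup time we describe the singularities only at the points covered by Theorem \ref{thm:tilt}.
\end{itemize}

\subsection{Outline of the proof of Theorem \ref{thm:main}}
\begin{itemize}
\item The linearisation at $u^1$ has the solutions $(1-t)^{-d/2}A(x)$ with $A$ affine. Constants come from time translations and linear functions from boosts. We show that, at the scale $1-t\simeq2^{-k}$, every solution consists of such a mode $A_k$ and an error which is square summable in $k$.
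\item The linear theory controls only the $\ell^2$ norm of the increments $\nabla A_{k+1}-\nabla A_k$. This does not bound $\nabla A_k$, and it is the difficulty that radial symmetry hides.
\item We recover the missing information from the blowup surface. In $H^{1/2}\times H^{-1/2}$ the nonlinearity obeys Lipschitz estimates in all dimensions. In this norm the time translation mode grows like $2^k$, and everything else grows at most like $2^{k/2}$. From this gap and a blowup criterion we deduce that a multiple of $A_k$ approximates $\T$ at scale $2^{-k}$.
\item An affine approximation at an extremum cannot be much steeper than its error. Hence $(A_k)$ is square summable, and a bootstrap argument closes.
\end{itemize}

\subsection{Related results}
Radial stability of $u^T$ in the energy space was proved by Donninger \cite{Don17} for $d=3$, by Donninger and Rao \cite{DR20} for $d=5$, and by Wallauch \cite{Wal23} for $3\leq d\leq6$. Wallauch \cite{Wal24} later treated radial supercritical equations at critical regularity, and Bringmann \cite{Bri20} considered random radial perturbations. Without symmetry, stability of the boosted ODE family above the scaling regularity is due to Donninger and Sch\"orkhuber \cite{DS16} for $d=3$, and to Ostermann \cite{Ost24} and Liu \cite{Liu25} in $H^k\times H^{k-1}$ with $k>d/2$. Kadar and Li \cite{KL26} study scattering and stability for ODE-type blowup surfaces.

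The link between the boost parameter and the slope of the blowup surface comes from the work of Merle and Zaag, who proved stability of the profile for subconformal powers \cite{MZ15,MZ16}. Their Lyapunov functional is not available for Eq.~\eqref{eq:nlw}. Our blowup criterion, Lemma \ref{lem:levine}, adapts the functionals of Hamza and Zaag \cite{HZ13} and of Killip, Stovall and Visan \cite{KSV14}, together with an argument of Antonini and Merle \cite{AM01}. As in \cite{Ost24}, we work in cones that are wider than the lightcone. Contracting in a weaker metric is a classical device \cite{Kat87,LS95}. For the Cauchy theory in high dimensions see \cite{BCLPZ13}; we prove the few facts that we need.

\section{Local theory and similarity coordinates}
Throughout, we use
\[
m:=\tfrac d2,\quad \alpha:=\tfrac4{d-2},\quad\gamma:=\min\{1,\alpha\},\quad q_*:=\tfrac{2(d+1)}{d-2},\quad r:=\tfrac{2(d+1)}{d-1},\quad r':=\tfrac{2(d+1)}{d+3}.
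\]
The pair $(q_*,q_*)$ is admissible, and $\frac1{r'}-\frac1r=\frac2{d+1}=\frac\alpha{q_*}$. Let $\H:=H^1\times L^2(\R^d)$ and $\W:=H^{1/2}\times H^{-1/2}(\R^d)$. For a ball $\B$, we let $\H(\B):=H^1\times L^2(\B)$, and $\W(\B)$ is the Hilbert space of restrictions of elements of $\W$, with the quotient norm. Unless stated otherwise, Lebesgue norms are taken in spacetime. We set
\[
D_hw:=w(.,.+h)-w,\qquad[w]_\varrho^2:=\int_{\R^d}\|D_hw\|_{L^\varrho}^2\frac{dh}{|h|^{d+1}},\qquad\|G\|_Y:=\|G\|_{L^{r'}}+[G]_{r'}.
\]

\subsection{Strichartz estimates for the free equation}
Let $P_j$, $j\geq0$, be inhomogeneous Littlewood--Paley projections in $x$. We use the standard inequalities
\begin{equation}\label{eq:LP}
\begin{gathered}
\|w\|_{L^\varrho}^2+[w]_\varrho^2\simeq\sum_j2^j\|P_jw\|_{L^\varrho}^2\quad(\varrho=r,r'),\\
\|w\|_{L^pL^q}^2\lesssim\sum_j\|P_jw\|^2_{L^pL^q}\quad(p\geq2,\ 2\leq q<\infty),\qquad\sum_j\|P_jG\|_{L^{r'}}^2\lesssim\|G\|^2_{L^{r'}}.
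\end{gathered}
\end{equation}
Let $I=[0,t_*]\subset[0,1]$ and $\Box v=G_1+G_2$ on $I\times\R^d$. The Strichartz estimates \cite{Str77,KT98} and Bernstein's inequality give, for admissible $(p,q)$,
\begin{equation}\label{eq:dyadic}
\begin{split}
&\|P_jv[.]\|_{L^\infty\H}+\|P_jv\|_{L^pL^q}+2^{j/2}\|P_jv\|_{L^r}\\
&\qquad\lesssim\|P_jv[0]\|_\H+2^{j/2}\|P_jG_1\|_{L^{r'}}+\|P_jG_2\|_{L^1L^2}.
\end{split}
\end{equation}
Suppose that $\Box v=V(t)v+G$ with $V$ bounded. Gronwall's inequality and summation in $j$ yield
\begin{align}
\|v[.]\|_{C(I,\W)}+\|v\|_{L^r}&\lesssim_V\|v[0]\|_\W+\|G\|_{L^{r'}},\label{eq:weak}\\
\|v[.]\|_{C(I,\H)}+\|v\|_{L^{q_*}}+\|v\|_{L^r}+[v]_r&\lesssim_V\|v[0]\|_\H+\|G\|_Y.\label{eq:strong}
\end{align}
By finite speed of propagation, \eqref{eq:weak} also holds on truncated cones $\{t\in I,\ |x|<R-t\}$, with data in $\W(\B_R)$.

\subsection{Maximal solutions}
\begin{lem}\label{lem:small}
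For small $\ff\in\H$, Eq.~\eqref{eq:nlw} has a solution $u\in L^{q_*}([0,1]\times\R^d)$ with $u[0]=\ff$, and $u[.]\in C([0,1],\H)$ depends continuously on $\ff$. If $\ff\in H^{3/2}\times H^{1/2}$, then $u[t]$ is bounded in this space.
\end{lem}
\begin{proof}
H\"older's inequality gives
\begin{equation}\label{eq:holder}
\|F(u)-F(\tilde u)\|_{L^{r'}}\lesssim(\|u\|_{L^{q_*}}+\|\tilde u\|_{L^{q_*}})^\alpha\|u-\tilde u\|_{L^r}.
\end{equation}
Taking for $\tilde u$ zero and the translates of $u$, we get $\|F(u)\|_Y\lesssim\|u\|_{L^{q_*}}^\alpha(\|u\|_{L^r}+[u]_r)$. By \eqref{eq:strong}, the Duhamel map preserves a small closed ball for the norm $\|u\|_{L^{q_*}}+\|u\|_{L^r}+[u]_r$. By Fatou's lemma this ball is complete in the $L^r$ metric, and by \eqref{eq:weak} the map is a contraction in that metric.

Two such solutions satisfy $\|u[t]-\tilde u[t]\|_\W\lesssim\|\ff-\tilde\ff\|_\W$. In particular, $\|D_hu[t]\|_\W\lesssim\|D_h\ff\|_\W$, which proves the last claim. Since $\|\ff\|_\H^2\simeq\|\ff\|_\W^2+\int\|D_h\ff\|^2_\W|h|^{-d-1}dh$, we also have
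\[
\|u[t]-\tilde u[t]\|_\H^2\lesssim\|\ff-\tilde\ff\|_\H^2+\int\min\{\|\ff-\tilde\ff\|_\W,\|D_h\ff\|_\W\}^2\frac{dh}{|h|^{d+1}}.
\]
Continuity follows by dominated convergence.
\end{proof}

\begin{defi}
A \emph{past set} is a relatively open set $\Omega\subset[0,\infty)\times\R^d$ that contains the closed backward lightcone of each of its points. A \emph{solution} on $\Omega$ is a distributional solution $u$ of Eq.~\eqref{eq:nlw} such that $(\zeta u)[.]\in C([0,\infty),\H)$ and $\zeta u\in L^{q_*}$ for all $\zeta\in C_c^\infty(\Omega)$.
\end{defi}

\begin{lem}\label{lem:max}
Let the data lie in $H^1_{\mathrm{loc}}\times L^2_{\mathrm{loc}}(\R^d)$.
\begin{enumerate}
\item[(a)] All solutions are restrictions of one maximal solution $u$. Its domain has the form $\Omega=\{0\leq t<\T(x)\}$, where $\T>0$ is $1$-Lipschitz or identically $\infty$.
\item[(b)] Let $\{t_0\}\times\B_\varrho(x_0)\subset\Omega$, and let $\tilde u$ be a maximal solution with initial time $t_0$ such that $\tilde u[t_0]=u[t_0]$ on $\B_\varrho(x_0)$. Within the cone $\{t\geq t_0,\ |x-x_0|<\varrho-(t-t_0)\}$, the two solutions have the same domain and coincide.
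\item[(c)] If $u_n[0]\to u[0]$ in $H^1_{\mathrm{loc}}\times L^2_{\mathrm{loc}}$, then each compact subset of $\Omega$ lies in the domain of $u_n$ for large $n$. Moreover, $u_n[t]\to u[t]$ in $\H(\B)$ whenever $\{t\}\times\overline\B\subset\Omega$.
\item[(d)] The identities obtained by multiplying the equation by $\zeta u$ or $\zeta\nabla_{t,x}u$, with $\zeta\in C_c^2(\Omega\cap\{t>0\})$, and integrating by parts are valid.
\end{enumerate}
\end{lem}
\begin{proof}
Given two solutions on a closed backward lightcone, cut the cone into time slabs on which both have small $L^{q_*}$ norm. Then \eqref{eq:weak} and \eqref{eq:holder} show, slab by slab, that they agree. Hence all solutions can be glued. Next,
\begin{equation}\label{eq:local}
\|(f,g)\|_{x,\varrho}\lesssim\|\nabla f\|_{L^2(\B_\varrho(x))}+\|f\|_{L^{\frac{2d}{d-2}}(\B_\varrho(x))}+\|g\|_{L^2(\B_\varrho(x))}.
\end{equation}
When this is small, scaling, extension and Lemma \ref{lem:small} give a solution in the cone over $\B_\varrho(x)$. So $\T>0$. The Lipschitz bound holds because $\Omega$ is a past set. This proves (a). For (b), restrict $u$ to the cone in one direction, and glue $\tilde u$ to $u$ in the other.

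For (c), fix a closed backward lightcone in $\Omega$. By compactness and \eqref{eq:local}, there is an $\eps>0$ such that $\|u[t]\|_{x,\varrho}$ is small for all $(t,x)$ in it and all $\varrho\leq2\eps$. By (b) and Lemma \ref{lem:small}, existence and convergence of $u_n$ propagate through the interior of the cone in time steps of length $\eps$.

Claim (d) is local, so by (b) it suffices to prove it for the solutions of Lemma \ref{lem:small}. By continuity we may assume that the data lie in $H^{3/2}\times H^{1/2}$. Sobolev embedding then gives $\nabla_{t,x}u\in L^\infty L^{\frac{2d}{d-1}}$ and $F(u)\in L^\infty L^{\frac{2d}{d+1}}$, and the identities follow by mollification.
\end{proof}

We use (b) without comment when we restart a solution at a later time.

\subsection{Perturbations of the ODE blowup}
Put $s:=1-t$. For $v=u-u^1$ the equation reads
\[
Lv=N(v),\qquad L:=\Box-m(m+1)s^{-2},\qquad N(v):=F(u^1+v)-F(u^1)-F'(u^1)v.
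\]
Since $\alpha\leq1$ precisely when $d\geq6$, we have
\begin{equation}\label{eq:pointwise}
|N(v)-N(\tilde v)|\lesssim(M(v)+M(\tilde v))|v-\tilde v|,\qquad M(v):=|v|^\alpha+1_{\{d\leq5\}}s^{\frac{d-6}2}|v|.
\end{equation}
Let $s_k:=2^{-k}$, $t_k:=1-s_k$ and $I_k:=[t_k,t_{k+1}]$, and define
\[
\|w\|_X:=\|w\|_{L^{q_*}}+[w]_r+\Big(\sum_{k\geq0}2^k\|w\|^2_{L^r(I_k\times\R^d)}\Big)^{1/2},\qquad\|w\|_{X(I)}:=\|1_Iw\|_X.
\]
The scaling about the point $(1,0)$ that maps $I_k$ to $I_0$ preserves the equation for $v$, and maps $X(I_k)$ isometrically to $X(I_0)$.

\begin{lem}\label{lem:nonlin}
If $w,\tilde w$ are supported in $\{|x|\leq Ks\}$ and have $X$ norm at most $1$, then
\[
\|N(w)-N(\tilde w)\|_{L^{r'}}\lesssim_K(\|w\|_X+\|\tilde w\|_X)^\gamma\|w-\tilde w\|_{L^r},\qquad\|N(w)\|_Y\lesssim_K\|w\|_X^{1+\gamma}.
\]
\end{lem}
\begin{proof}
For $d\leq5$ we have $2\leq\frac{d+1}2\leq r$, and H\"older's inequality gives
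\[
\|s^{\frac{d-6}2}w\|_{L^{(d+1)/2}(I_k\times\R^d)}\lesssim_K2^{k/2}\|w\|_{L^r(I_k\times\R^d)}.
\]
Therefore $\|M(w)\|_{L^{(d+1)/2}}\lesssim_K\|w\|_X^\gamma$ in all dimensions, and the same bound holds for spatial translates of $w$. Now apply \eqref{eq:pointwise} to the pairs $(w,\tilde w)$, $(w,0)$ and $(w,w(.,.+h))$.
\end{proof}

\begin{lem}\label{lem:fixed}
Let $I=[0,t_*]$ with $t_*<1$. Constants and smallness thresholds may depend on $t_*$, $\chi$ and $R$.
\begin{enumerate}
\item[(a)] Let $\chi\in C_c^\infty(I\times\R^d)$, and let $Lv^0=0$ with $v^0[0]\in\H$. If $\|\chi v^0\|_{X(I)}$ is small, then $Lv=N(\chi v)$ has a solution on $I\times\R^d$ with $v[0]=v^0[0]$ and
\[
\|(v-v^0)[.]\|_{C(I,\H)}+\|v-v^0\|_{X(I)}+\|\chi(v-v^0)\|_{X(I)}\lesssim\|\chi v^0\|_{X(I)}^{1+\gamma}.
\]
\item[(b)] Let $u=u^1+v$ be a maximal solution and $R\geq2$. If $\|v[0]\|_{\H(\B_R)}$ is small, then $\mathcal C:=\{t\in I,\ |x|<R-t\}\subset\Omega$ and
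\[
\|v\|_{L^{q_*}(\mathcal C)}+\sup_{t\in I}\|v[t]\|_{\H(\B_{R-t})}\lesssim\|v[0]\|_{\H(\B_R)}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $L^{-1}$ be the solution operator with zero data. By \eqref{eq:weak}, \eqref{eq:strong} and Lemma \ref{lem:nonlin}, the map $w\mapsto\chi v^0+\chi L^{-1}N(w)$ is an $L^r$ contraction of the set of $w$ that are supported in $\operatorname{supp}\chi$ and satisfy $\|w\|_{X(I)}\leq2\|\chi v^0\|_{X(I)}$. For its fixed point, $v=v^0+L^{-1}N(w)$ proves (a). For (b), extend $v[0]$ from $\B_R$ to $\R^d$ and apply (a) on a slightly longer interval, with $\chi=1$ for $|x|\leq R$.
\end{proof}

We use similarity coordinates only at the times $t_k$, and associate with a function $v$ the states
\[
\vf_k(y):=\big(s_k^\beta v(t_k,s_ky),\ s_k^m\partial_tv(t_k,s_ky)\big).
\]
Let $\gf:=(1,m)$, and for an affine function $A$ let $|A|:=|A(0)|+|\nabla A|$. The function $v=s^{-m}A(x)$ solves $Lv=0$, and its states are $\vf_k=(2^kA(0)+\nabla A\cdot y)\gf$.

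\section{Strichartz estimates}
The potential in $L$ does not depend on $x$, so we can treat each frequency separately.

\begin{lem}\label{lem:freq}
Let $Lv=G$ on $[0,1)\times\R^d$ with $v[0]\in\W$ and $G\in L^{r'}$. Put
\[
e_j:=\|P_jv[0]\|_\H+2^{j/2}\|P_jG\|_{L^{r'}},\qquad z_j:=s^mP_jv.
\]
On $[0,t_j]$ we have, for admissible $(p,q)$,
\begin{equation}\label{eq:high}
\|P_jv[.]\|_{L^\infty\H}+\|P_jv\|_{L^pL^q}+2^{j/2}\|P_jv\|_{L^r}\lesssim e_j.
\end{equation}
On $[t_j,1)\times\R^d$ we have, for $i=0,1,2$,
\begin{equation}\label{eq:low}
|\nabla^iz_j|\lesssim2^{(i-1)j}e_j,\qquad|\nabla^i\partial_tz_j|\lesssim2^{(i+1)j}s\,e_j.
\end{equation}
\end{lem}
\begin{proof}
We have $\|P_jv(t)\|_{L^2(\R^d)}\lesssim2^{-j}\|P_jv[t]\|_\H$ and $\int_0^{t_j}2^{-j}s^{-2}dt\leq1$. So \eqref{eq:high} follows from \eqref{eq:dyadic} and Gronwall's inequality.

For \eqref{eq:low}, rescale $[t_j,1)$ to $[0,1)$. We obtain a solution of $Lw=\tilde G$ with Fourier support in a fixed ball. By \eqref{eq:high} and Bernstein's inequality, $\|w[0]\|_{L^2\times L^2}+\|\tilde G\|_{L^1L^2}\lesssim e_j$. As a function of $s$, $z=s^mw$ solves
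\begin{equation}\label{eq:z}
\partial_s^2z-\frac ds\partial_sz=\Delta z+s^m\tilde G.
\end{equation}
Hence
\[
\partial_sz(s)=s^d\partial_sz(1)-\int_s^1\Big(\frac s\sigma\Big)^d\big(\Delta z(\sigma)+\sigma^m\tilde G(\sigma)\big)d\sigma.
\]
With norms taken in $L^2(\R^d)$, we have $\|\Delta z\|\lesssim\|z\|$, and Gronwall's inequality gives $\|z\|+\|\partial_sz\|\lesssim e_j$. Since $\int_s^1(s/\sigma)^dd\sigma\leq s$ and $(s/\sigma)^d\sigma^m\leq s^m\leq s$, the same formula improves this to $\|\partial_sz\|\lesssim se_j$. It remains to use Bernstein's inequality and $z_j(s,x)=2^{-j}z(2^js,2^jx)$.
\end{proof}

From now on $R\in\{2,4\}$ and $\chi(t,x):=\chi_0(x/s)$, where $\chi_0\in C_c^\infty(\B_{2R},[0,1])$ equals $1$ on $\B_R$.

\begin{lem}\label{lem:lin}
Let $Lv=G$ on $[0,1)\times\R^d$ with $E:=\|v[0]\|_\H+\|G\|_Y<\infty$. There are affine functions $B_k$ and numbers $\eps_k\geq0$ with $\sum_k\eps_k^2\lesssim E^2$ such that
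\begin{gather}
\|\vf_k-B_k\gf\|_{\W(\B_R)}+\|\vf_{k+1}-2B_k(./2)\gf\|_{\W(\B_R)}\lesssim\eps_k,\label{eq:lin1}\\
\|\vf_k-B_k\gf\|_{\H(\B_R)}\lesssim E,\qquad\lim_{k\to\infty}\|\vf_k-B_k\gf\|_{\H(\B_R)}=0,\label{eq:lin2}\\
\eps_k+|B_k|\simeq\eps_k+\Big(\int_{I_k}s^{-3}\|v(t)\|^2_{L^2(\B_s)}dt\Big)^{1/2}.\label{eq:lin3}
\end{gather}
Moreover, for all $n\geq1$ and admissible $(p,q)$,
\begin{equation}\label{eq:lin4}
\|\chi v\|_{X([0,t_n])}+\|\chi v\|_{L^p([0,t_n])L^q}\lesssim E+\Big(\sum_{k<n}\|\vf_k\|^2_{\W(\B_R)}\Big)^{1/2}.
\end{equation}
\end{lem}
\begin{proof}
Set $\eps_k:=\sum_j2^{-|j-k|/2}e_j$. By \eqref{eq:LP}, $\sum\eps_k^2\lesssim\sum e_j^2\lesssim E^2$. Let $\tilde B_k$ be the first order Taylor polynomial of $\sum_{j\leq k}z_j(t_k,.)$ at $x=0$, and let $B_k(y):=2^k\tilde B_k(2^{-k}y)$. On $I_k$ we decompose
\[
v=s^{-m}\tilde B_k+v^\flat+v^\sharp,\qquad v^\sharp:=\sum_{j>k}P_jv.
\]
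By \eqref{eq:low} and Taylor's theorem, on $I_k\times\B_{2Rs_k}$,
\[
|v^\flat|+s_k|\nabla_{t,x}v^\flat|\lesssim s_k^{-\beta}\sum_{j\leq k}2^{j-k}e_j\leq s_k^{-\beta}\eps_k.
\]
By \eqref{eq:high},
\begin{equation}\label{eq:sharp}
2^{k/2}\|v^\sharp\|_{L^r(I_k\times\R^d)}\lesssim\eps_k.
\end{equation}
For $j>k$, the contributions of $P_jv$ to $\vf_k$ and $\vf_{k+1}$ have frequency $\simeq2^{j-k}$. Their norms are therefore $O(e_j)$ in $\H$ and $O(2^{(k-j)/2}e_j)$ in $\W$. This gives \eqref{eq:lin1}, and it bounds the norm in \eqref{eq:lin2} by a multiple of $\eps_k+(\sum_{j>k}e_j^2)^{1/2}$. By H\"older's inequality, $v^\flat+v^\sharp$ contributes $O(\eps_k)$ to the last norm in \eqref{eq:lin3}, while that norm of $s^{-m}\tilde B_k$ is $\simeq|B_k|$. This proves \eqref{eq:lin3}.

We turn to \eqref{eq:lin4}. After rescaling $I_k$ to $I_0$, the function $\chi(v-v^\sharp)$ has fixed compact support and $C^1$ norm $\lesssim|B_k|+\eps_k\lesssim\|\vf_k\|_{\W(\B_R)}+\eps_k$. All time exponents in \eqref{eq:lin4} are at least $2$, so these bounds may be summed in $\ell^2$.

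Next, $v^\sharp=\sum_j1_{[0,t_j]}P_jv$ almost everywhere. Thus \eqref{eq:LP}, \eqref{eq:high} and \eqref{eq:sharp} give $\|v^\sharp\|_X+\|v^\sharp\|_{L^pL^q}\lesssim E$. Multiplication by $\chi$ produces one further term, which satisfies
\[
\int\|v^\sharp D_h\chi\|_{L^r}^2\frac{dh}{|h|^{d+1}}\lesssim\sum_k\|v^\sharp\|^2_{L^r(I_k\times\R^d)}\int\min\{1,2^k|h|\}^2\frac{dh}{|h|^{d+1}}\lesssim\sum_k\eps_k^2.\qedhere
\]
\end{proof}

For solutions of $Lv=0$, finite speed of propagation shows that $\vf_0\mapsto\vf_1$ defines a bounded operator $\Sf$ on $\W(\B_2)$. By scaling, $\vf_k=\Sf^k\vf_0$.

\begin{lem}\label{lem:gap}
There is a bounded linear functional $\ell$ on $\W(\B_2)$ such that
\[
\|\Sf^k\ff-2^k\ell(\ff)\gf\|_{\W(\B_2)}\lesssim2^{k/2}\|\ff\|_{\W(\B_2)}.
\]
Moreover, $\ell(\Sf\ff)=2\ell(\ff)$, and $\ell(A\gf)=A(0)$ for affine $A$.
\end{lem}
\begin{proof}
Let $\|\ff\|_{\W(\B_2)}=1$. Extend $\ff$ to $\W$ with the same norm and apply Lemma \ref{lem:freq} with $G=0$, so that $\sum2^{-j}e_j^2\lesssim1$. The frequencies $j>k$ contribute $O((\sum_{j>k}2^{k-j}e_j^2)^{1/2})=O(2^{k/2})$ to the $\W$ norm of $\vf_k$.

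By \eqref{eq:low}, $z_j$ extends continuously to $t=1$, and the series $\ell(\ff):=\sum_jz_j|_{t=1,x=0}$ converges. For $t=t_k$ and $|x|\leq2s_k$,
\[
\Big|\sum_{j\leq k}z_j-\ell(\ff)\Big|\lesssim s_k\sum_{j\leq k}e_j+\sum_{j>k}2^{-j}e_j\lesssim2^{-k/2},\qquad\Big|\nabla_{t,x}\sum_{j\leq k}z_j\Big|\lesssim2^{k/2}.
\]
The $k$-th state of $s^{-m}z$ is $(2^kz,\,m2^kz+\partial_tz)(t_k,s_ky)$, so the estimate follows. It shows that $\ell(\ff)\gf=\lim2^{-k}\Sf^k\ff$, which gives the remaining claims.
\end{proof}

\section{Nonlinear Theory}
Let $u=u^1+v$ be a maximal solution. We say that $\vf_k$ \emph{exists} if $\{t_k\}\times\overline{\B_{Rs_k}}\subset\Omega$. In this case, let $A_k\gf$ be the orthogonal projection of $\vf_k$ in $\W(\B_R)$ onto $\{A\gf:A\text{ affine}\}$, and put
\[
\eta_k:=\|\vf_k\|_{\H(\B_R)},\qquad\omega_k:=\|\vf_k\|_{\W(\B_R)},\qquad\rho_k:=\|\vf_k-A_k\gf\|_{\W(\B_R)}.
\]
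Then $|A_k|+\rho_k\simeq\omega_k\lesssim\eta_k$. By Lemma \ref{lem:fixed}(b), if $\eta_k$ is small, then $\vf_{k+1}$ exists and
\begin{equation}\label{eq:step}
\eta_{k+1}+\sup_{t\in I_k}\|v[t]\|_{0,1-t}\lesssim\eta_k.
\end{equation}
Finally, set
\[
\Lambda_n^2:=\sum_{k<n}\omega_k^2,\qquad E_n:=\eta_0+\Lambda_n^{1+\gamma},\qquad\D_n^2:=\int_0^{t_n}s^{-3}\|v(t)\|^2_{L^2(\B_s)}dt.
\]

\subsection{A conditional estimate}
The critical norms remain under control as long as the weak norms $\omega_k$ are small in $\ell^2$.

\begin{lem}\label{lem:cond}
Suppose that $\vf_k$ exists for $k<n$ and that $\eta_0+\Lambda_n$ lies below a small constant depending only on $d$. Then $\vf_n$ exists, and uniformly in $n$,
\begin{gather}
\sum_{k\leq n}\rho_k^2+\sum_{k<n}|\nabla A_{k+1}-\nabla A_k|^2\lesssim E_n^2,\label{eq:c1}\\
\eta_k\lesssim\omega_k+E_n\lesssim\eta_0+\Lambda_n\qquad(k\leq n),\label{eq:c2}\\
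\|v\|_{L^pL^q(\Gamma_{1,0}\cap\{t<t_n\})}+\D_n\lesssim\eta_0+\Lambda_n,\qquad\Lambda_{n+1}\lesssim\D_n+E_n.\label{eq:c3}
\end{gather}
If the assumptions hold for all $n$, then $\eta_k\to0$.
\end{lem}
\begin{proof}
The case $n=0$ is trivial. Let $\kappa:=\eta_0+\Lambda_n$, and extend $v[0]$ from $\B_R$ to $\tilde v[0]\in\H$ with norm $O(\eta_0)$. By induction on $k\leq n$, we construct a solution of $L\tilde v=N(\chi\tilde v)$ on $[0,t_k]\times\R^d$ with $\|\chi\tilde v\|_{X([0,t_k])}\leq2C_1\kappa$, where $C_1$ is fixed below.

Suppose this has been done for some $k<n$. Then $u^1+\tilde v$ solves Eq.~\eqref{eq:nlw} on the past set $\{t<t_k,\ |x|<Rs\}$. So $\tilde v=v$ there, and by continuity $\tilde\vf_i=\vf_i$ on $\B_R$ for $i\leq k$. Continue $\tilde v$ to $[0,1)$ as a solution of $L\tilde v=1_{[0,t_k]}N(\chi\tilde v)$. By \eqref{eq:lin4} and Lemma \ref{lem:nonlin},
\[
\|\chi\tilde v\|_{X([0,t_{k+1}])}\leq C_1\kappa+C(2C_1\kappa)^{1+\gamma},
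\]
where $C_1$ depends only on the constants in \eqref{eq:lin4} and in the extension. Lemma \ref{lem:fixed}(a), rescaled to $I_k$, replaces $\tilde v$ on $I_k$ by a solution of the nonlinear equation. This changes the norm by $O((C_1\kappa)^{1+\gamma})$, so the induction closes for small $\kappa$.

Now apply Lemma \ref{lem:lin} with $G=1_{[0,t_n]}N(\chi\tilde v)$, for which $E\lesssim E_n$. By \eqref{eq:lin1} and \eqref{eq:lin2}, $\eta_{n-1}\lesssim\omega_{n-1}+E_n$ is small. Hence $\vf_n$ exists, and it equals $\tilde\vf_n$ on $\B_R$. For $k<n$, \eqref{eq:lin1} gives
\[
\rho_k+\rho_{k+1}+|A_k-B_k|+|A_{k+1}-2B_k(./2)|\lesssim\eps_k,\qquad\omega_{k+1}\lesssim|B_k|+\eps_k\lesssim\omega_k+\eps_k.
\]
As $B_k$ and $2B_k(./2)$ have the same gradient, \eqref{eq:c1} follows. The bounds \eqref{eq:c2} and \eqref{eq:c3} follow from these inequalities and \eqref{eq:lin1}--\eqref{eq:lin4}. For the last claim, carry out the construction for all $k$ with $\kappa=\eta_0+\sup_n\Lambda_n$, and use \eqref{eq:lin2} and $|B_k|\lesssim\omega_k+\eps_k\to0$.
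\end{proof}

\subsection{Locating the blowup surface}
In the next three lemmas we take $R=2$. We start by showing that blowup does occur.

\begin{lem}\label{lem:levine}
If $\eta_0$ is small, then $\T(0)\leq\frac32$.
\end{lem}
\begin{proof}
Suppose that $(\frac32,0)\in\Omega$. Write $u=(\frac32-t)^{-\beta}w(\tau,y)$ with $\tau=-\log(\frac32-t)$ and $y=x/(\frac32-t)\in\B_1$. Let $\mu:=(1-|y|^2)^d$, $\mu_1:=(1-|y|^2)^{d-1}$ and $\lambda:=d+\frac12$. The equation becomes
\begin{align*}
w_{\tau\tau}={}&\mu^{-1}\operatorname{div}\big(\mu(\nabla w-(y\cdot\nabla w)y)\big)+2\lambda\,y\cdot\nabla w-2y\cdot\nabla w_\tau\\
&-(d-1)w_\tau-\beta(\beta+1)w+F(w).
\end{align*}
With $Q:=|\nabla w|^2-(y\cdot\nabla w)^2$ and integrals over $\B_1$, define
\[
\mathcal E:=\int\Big(\frac{w_\tau^2+Q}2-\frac{|w|^{\alpha+2}}{\alpha+2}\Big)\mu,\qquad\mathcal J:=\int ww_\tau\mu,\qquad H:=\mathcal E-\lambda\mathcal J,
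\]
and $Z:=\int(|ww_\tau|+w^2)\mu_1$. We multiply the equation by $w_\tau\mu$ and by $w\mu$, as Lemma \ref{lem:max}(d) allows, and use $\operatorname{div}(y\mu)=3d\mu-2d\mu_1$. This gives
\begin{align*}
\mathcal E'&=2\lambda\int(w_\tau^2+w_\tau\,y\cdot\nabla w)\mu-2d\int w_\tau^2\mu_1+O(Z),\\
\mathcal J'&=\int(w_\tau^2-Q+|w|^{\alpha+2}+2w_\tau\,y\cdot\nabla w)\mu+O(Z).
\end{align*}
The mixed terms cancel in $H'$, and we obtain
\[
H'=2\lambda H-\frac{\lambda\alpha}{\alpha+2}\int|w|^{\alpha+2}\mu-2d\int w_\tau^2\mu_1+O(Z).
\]
Since $\mu(1-|y|^2)^{-d/2}$ is integrable, H\"older's inequality gives $\int w^2\mu_1\lesssim(\int|w|^{\alpha+2}\mu)^{\frac2{\alpha+2}}$. By Young's inequality, $H'\leq2\lambda(H+C_0)$ with $C_0$ depending only on $d$. As $(\frac32,0)\in\Omega$, \eqref{eq:local} shows that $H$ stays bounded as $\tau\to\infty$. Thus $e^{-2\lambda\tau}(H+C_0)$ is nonincreasing and tends to zero. Consequently $H\geq-C_0$ at all times.

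Now compute the same functional for $u^1$. In this case $\frac12(w_\tau+\beta w)^2=\frac{w^{\alpha+2}}{\alpha+2}$, so $H\leq-(\lambda+\beta)\mathcal J\to-\infty$ as $t\to1$. Fix a time $t_*<1$ at which this value is below $-C_0-1$. By Lemma \ref{lem:fixed}(b), the value of $H$ for $u$ at time $t_*$ is below $-C_0$ if $\eta_0$ is small. This is a contradiction.
\end{proof}

Put $b_k:=\ell(\vf_k)$, $\xi_k:=\|\vf_k-b_k\gf\|_{\W(\B_2)}$ and $\nu_k:=\|\vf_{k+1}-\Sf\vf_k\|_{\W(\B_2)}$.

\begin{lem}\label{lem:onestep}
If $\eta_k$ is small, then $\nu_k\lesssim b_k^2+\eta_k^\gamma\xi_k$. Moreover, there is a constant $C_2>1$ such that, whenever $C_2^n\eta_0$ is small, $\vf_n$ exists and
\begin{equation}\label{eq:crude}
\eta_n\leq C_2^n\eta_0,\qquad\|\vf_n-\Sf^n\vf_0\|_{\W(\B_2)}\leq C_2^n\eta_0^\gamma\omega_0.
\end{equation}
\end{lem}
\begin{proof}
By scaling we may take $k=0$. We work on the bounded set $\{t\in I_0,\ |x|<2-t\}$, where $\|v\|_{L^{q_*}}+|b_0|\lesssim\eta_0$. The function $\hat v:=v-b_0s^{-m}$ solves $L\hat v=N(v)$. By \eqref{eq:weak},
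\[
\|\hat v\|_{L^r}\lesssim\xi_0+\|N(v)\|_{L^{r'}},\qquad\nu_0\lesssim\|N(v)\|_{L^{r'}}.
\]
Since $F$ is smooth on $(0,\infty)$, we have $|N(b_0s^{-m})|\lesssim b_0^2$. So \eqref{eq:pointwise} gives $\|N(v)\|_{L^{r'}}\lesssim b_0^2+\eta_0^\gamma\|\hat v\|_{L^r}$, and the first claim follows by absorption. It implies $\nu_k\lesssim\eta_k^\gamma\omega_k$, and iterating this bound and \eqref{eq:step} yields \eqref{eq:crude}.
\end{proof}

The central point is that the weak norm controls the blowup time.

\begin{lem}\label{lem:time}
If $\eta_0$ is small, then
\begin{equation}\label{eq:lip}
|\T(0)-1|\lesssim\omega_0.
\end{equation}
Moreover, there is a constant $C$ such that, for every $\eps>0$ and all $\eta_0$ small in terms of $\eps$,
\begin{equation}\label{eq:diff}
|\T(0)-1|\leq C|\ell(\vf_0)|+\eps\omega_0.
\end{equation}
\end{lem}
\begin{proof}
Fix a small $\kappa>0$ and assume $\eta_0,\omega_0\leq\kappa$. We claim that, whenever $2^n\omega_0\leq\kappa$, the states $\vf_0,\dots,\vf_n$ exist and
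\[
\sum_{k<n}2^{-k}\nu_k\leq\omega_0.
\]
This is clear for $n=0$. Assume it for some such $n$. From
\[
\vf_k=\Sf^k\vf_0+\sum_{i<k}\Sf^{k-1-i}(\vf_{i+1}-\Sf\vf_i)
\]
and Lemma \ref{lem:gap} we get, for $k\leq n$,
\[
|b_k|+\omega_k\lesssim2^k\omega_0,\qquad\xi_k\lesssim2^{k/2}\omega_0+\sum_{i<k}2^{(k-i)/2}\nu_i.
\]
Hence $\Lambda_{n+1}\lesssim\kappa$ and $\sum_{k\leq n}2^{-k}\xi_k\lesssim\omega_0$. By Lemma \ref{lem:cond}, $\vf_{n+1}$ exists and $\eta_k\lesssim\kappa$ for $k\leq n$. Lemma \ref{lem:onestep} now gives
\[
\sum_{k\leq n}2^{-k}\nu_k\lesssim2^n\omega_0^2+\kappa^\gamma\omega_0\lesssim\kappa^\gamma\omega_0.
\]
For small $\kappa$ this proves the claim.

In particular, $\eta_n\lesssim\kappa$ whenever $2^n\omega_0\leq\kappa$. Lemma \ref{lem:levine}, applied from time $t_n$, shows that $t_n<\T(0)\leq t_n+\frac32s_n$, so $|\T(0)-1|\leq2^{-n}$. Taking $n$ maximal, or letting $n\to\infty$ if $\omega_0=0$, proves \eqref{eq:lip}.

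For \eqref{eq:diff}, apply \eqref{eq:lip} from time $t_n$, and use \eqref{eq:crude} and Lemma \ref{lem:gap}:
\[
|\T(0)-1|\lesssim2^{-n}\omega_n\lesssim|\ell(\vf_0)|+2^{-n/2}\omega_0+C_2^n\eta_0^\gamma\omega_0.
\]
Choose first $n$ large and then $\eta_0$ small.
\end{proof}

\begin{lem}\label{lem:affine}
Let $R=4$. There is a constant $C$ such that, for every $\eps>0$, if $\vf_k$ exists and $\eta_k$ is small in terms of $\eps$, then
\[
\Big|2^k\big(\T(2^{-k}y)-1\big)+\frac{A_k(y)}{\beta c_d}\Big|\leq C\rho_k+\eps\omega_k\qquad\text{for all }|y|\leq1.
\]
\end{lem}
\begin{proof}
By scaling we may take $k=0$. Fix $|y|\leq1$ and put $\lambda:=1-A_0(y)/(\beta c_d)=1+O(\omega_0)$. The solution $\hat u(t,x):=\lambda^\beta u(\lambda t,y+\lambda x)$ has blowup time $\T(y)/\lambda$ at $x=0$. Since
\[
(\lambda^\beta c_d,\lambda^m\beta c_d)-u^1[0]=-A_0(y)\gf+O(\omega_0^2),
\]
we have, in $\W(\B_2)$,
\[
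\hat u[0]-u^1[0]=(\nabla A_0\cdot x)\gf+O(\rho_0+\omega_0^2).
\]
The left-hand side is $O(\eta_0)$ in $\H(\B_2)$ and $O(\omega_0)$ in $\W(\B_2)$, and $\ell$ annihilates the first term on the right. Applying \eqref{eq:diff} to $\hat u$, with a smaller $\eps$, gives $|\T(y)-\lambda|\leq C\rho_0+\eps\omega_0$.
\end{proof}

\section{Proof of the main results}
In the setting of Theorem \ref{thm:main}, we measure the tilt of the blowup surface at $x_0$ by
\[
\theta_k:=\frac{2^k}T\sup_{|h|\leq2^{-k}T}\min\{\T(x_0+h)-T,\ T-\T(x_0-h)\}\geq0,\qquad\Theta^2:=\sum_{k\geq0}\theta_k^2.
\]
We compare it with the scale invariant quantity
\[
\D^2:=\int_0^T(T-t)^{-3}\|u(t,.)-u^T(t)\|^2_{L^2(\B_{T-t}(x_0))}dt.
\]
By H\"older's inequality, $\D\lesssim\|u-u^T\|_{L^2L^{2d/(d-3)}(\Gamma_{T,x_0})}$.

\begin{thm}\label{thm:tilt}
Assume \eqref{eq:hyp} with $\delta\leq\delta_0$, and suppose that $\min\{\Theta,\D\}\leq\delta_0$. If $\delta_0$ is small, then $\delta+\Theta\simeq\delta+\D$. Moreover, \eqref{eq:stab} holds with $\delta+\Theta$ in place of $\delta$, and \eqref{eq:conv} holds.
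\end{thm}
\begin{proof}
By \eqref{eq:lip}, $|T-1|\lesssim\delta$. Replacing $u$ by $T^\beta u(Tt,x_0+Tx)$, we may assume that $x_0=0$ and $\T(0)=1$. We take $R=4$, so that $\eta_0\lesssim\delta$.

Suppose that $\vf_k$ exists and that $\eta_k$ is small. Lemma \ref{lem:affine} at $y=0$ gives $|A_k(0)|\lesssim\rho_k+\eps\omega_k$. If $\nabla A_k\neq0$, the same lemma at $y=\pm\nabla A_k/|\nabla A_k|$ gives $|\nabla A_k|\lesssim\theta_k+\rho_k+\eps\omega_k$. Recall that $\omega_k\simeq|A_k|+\rho_k$. Fixing $\eps$ small and absorbing, we obtain the first two of the inequalities
\begin{equation}\label{eq:key}
\omega_k\lesssim|\nabla A_k|+\rho_k,\qquad\omega_k\lesssim\theta_k+\rho_k,\qquad\theta_k\lesssim\omega_k.
\end{equation}
The third is immediate from the lemma.

Let $\kappa:=\delta+\min\{\Theta,\D\}$. We show by induction that $\vf_k$ exists for $k<n$ and that $\Lambda_n\leq C_3\kappa$, for a large constant $C_3$. The case $n=0$ is trivial. If the claim holds for $n$, then by Lemma \ref{lem:cond}, $\vf_n$ exists and $\eta_k$ is small for $k\leq n$. From \eqref{eq:key} and \eqref{eq:c1} we get $\Lambda_{n+1}\lesssim\Theta+E_n$, and from \eqref{eq:c3} we get $\Lambda_{n+1}\lesssim\D+E_n$. Thus
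\[
\Lambda_{n+1}\leq C\kappa+C(C_3\kappa)^{1+\gamma}\leq C_3\kappa,
\]
provided that $C_3=2C$ and $\delta_0$ is small.

Now \eqref{eq:key} and \eqref{eq:c3} give $\Theta+\D\lesssim\kappa$. Estimate \eqref{eq:stab}, with $\kappa$ on the right, follows from \eqref{eq:c2}, \eqref{eq:step} and \eqref{eq:c3}. Finally, $\eta_k\to0$ by Lemma \ref{lem:cond}. For fixed $i$ and large $k$, Lemma \ref{lem:fixed}(b), applied from time $t_k$ with $t_*=1-2^{-i-1}$, gives $\|v[t]\|_{0,2^i(1-t)}\lesssim_i\eta_k$ for $t\in I_{k+i}$. This proves \eqref{eq:conv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have already seen that $|T-1|\lesssim\delta$.

(i) If the data are even about $x_0$, then so is $\T$, by uniqueness. Hence $\Theta=0$ in each of the three cases, and Theorem \ref{thm:tilt} applies.

(ii) Normalise as in the last proof, so that $\T(0)=1$ and $\T\geq T_*$ on $\overline{\B_1}$. Let $t<T_*$, and choose $n_*$ with $t\in I_{n_*}$. Then $1-T_*<2^{-n_*}$, so $\theta_k\leq2^{k-n_*}$. Put $J:=\lceil\log_2(1/\delta)\rceil$ and $k_0:=\max\{0,n_*-J\}$.

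We show by induction on $n\leq n_*+1$ that $\vf_k$ exists for $k<n$ and that $\Lambda_n\leq C_4J\delta$. Assume this for some $n\leq n_*$. If $\delta_0$ is small in terms of $C_4$, then $(C_4J\delta)^{1+\gamma}\leq\delta$. So Lemma \ref{lem:cond} applies with $E_n\lesssim\delta$, and \eqref{eq:key} holds for $k\leq n$. Using \eqref{eq:c1}, or just $\omega_0\lesssim\delta$ if $k_0=0$, we find
\[
\sum_{k\leq\min\{n,k_0\}}\omega_k^2\lesssim4^{-J}+\delta^2\lesssim\delta^2.
\]
There are at most $J$ indices with $k_0<k\leq n$. For these, \eqref{eq:key}, \eqref{eq:c1} and the Cauchy--Schwarz inequality give
\[
\omega_k\lesssim\rho_k+|\nabla A_{k_0}|+\sum_{k_0\leq i<k}|\nabla A_{i+1}-\nabla A_i|\lesssim\sqrt J\,\delta.
\]
Thus $\Lambda_{n+1}\lesssim J\delta$ with a constant independent of $C_4$, which closes the induction. For $n=n_*$, \eqref{eq:c2} gives $\eta_{n_*}\lesssim\omega_{n_*}+E_{n_*}\lesssim\sqrt J\delta$, and (ii) follows from \eqref{eq:step}.

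(iii) Let $\Psi(\sigma)$ be the multiple of $\sigma^{(d+1)/2}Y_{(d+1)/2}(\sigma)$ with $\Psi(0)=1$, where $Y_{(d+1)/2}$ is the Bessel function of the second kind. Then
\[
\Psi''-\frac d\sigma\Psi'+\Psi=0,\qquad|\Psi(\sigma)|+|\Psi'(\sigma)|\lesssim(1+\sigma)^m.
\]
Choose a real Schwartz function $\varphi$ with Fourier support in the annulus of radii $1$ and $2$, such that $\partial_1\varphi(0)=1$. Set
\[
\phi:=n^{-1/2}\sum_{j=1}^n2^{-j}\varphi(2^j.),\qquad w:=s^{-m}\Psi(s|\nabla|)\phi.
\]
By \eqref{eq:z}, $Lw=0$, and by orthogonality $\|w[0]\|_\H\lesssim\|\phi\|_{H^{m+1}}\lesssim1$. For $|y|\leq2$, the $y_1$ derivative of the first component of $\Sf^nw[0]$ equals
\[
n^{-1/2}\sum_{j=1}^n\big(\Psi(2^{j-n}|\nabla|)\partial_1\varphi\big)(2^{j-n}y)=n^{-1/2}\sum_{j=1}^n\big(1+O(2^{j-n})\big)=\sqrt n+O(1).
\]
Take $(f,g):=u^1[0]+c\delta w[0]$ and $n:=\lfloor c\log_2(1/\delta)\rfloor$. Here $c\in(0,\frac12]$ is so small that $c\|w[0]\|_\H\leq1$ and $C_2^n\leq\delta^{-\gamma/2}$. By \eqref{eq:crude}, $\vf_n=c\delta\Sf^nw[0]+O(\delta)$ in $\W(\B_2)$. Testing the $y_1$ derivative of the first component against a fixed bump function supported in $\B_{1/2}$, we obtain
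\[
\|\nabla u(t_n,.)\|_{L^2(\B_{s_n/2})}\gtrsim\delta\sqrt n
\]
for small $\delta$. Finally, \eqref{eq:lip} at every centre gives $\inf\T\geq1-C\delta\geq t_n+s_n/2$. So $t=t_n$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}]
Let $\ff\in\dot H^1\times L^2(\R^d)$ and $\varrho>0$. By \eqref{eq:local} and Lemma \ref{lem:small}, $\T\geq\varrho$ outside a compact set, uniformly for data near $\ff$. In particular, $\Sigma$ is compact and nonempty if $\T\not\equiv\infty$. Now let $\ff_n\to\ff\in\mathcal O$, and mark the objects belonging to $\ff_n$ by an index $n$. Together with Lemma \ref{lem:max}(c), the exterior bound gives
\begin{equation}\label{eq:lsc}
\liminf_{n\to\infty}\ \inf_S\T_n\geq\inf_S\T\qquad\text{for every closed set }S\subset\R^d.
\end{equation}

Let $0<\eps<T_+$. For each $x\in\Sigma$, choose a sign and a scale $\sigma=\sigma(x)\in(0,\eps)$ such that the data of the solution
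\[
(t,y)\mapsto\pm\sigma^\beta u(T_+-\sigma+\sigma t,\ x+\sigma y)
\]
lie within $\delta_0/2$ of $u^1[0]$ in $\H(\B_6)$. Finitely many balls $\B_{\sigma(x)}(x)$ cover $\Sigma$; let $U$ be their union. By \eqref{eq:lsc} and Lemma \ref{lem:max}(c), for large $n$ the same finitely many rescalings of $u_n$ are defined at $t=0$ and satisfy \eqref{eq:hyp} with $\delta=\delta_0$ at every centre in $\B_1$.

Theorem \ref{thm:main} then gives $T_{+,n}\leq T_++C\eps$. Since $\eps$ is arbitrary, this and \eqref{eq:lsc} show that $T_{+,n}\to T_+$. As $\inf_{\R^d\setminus U}\T>T_+$, \eqref{eq:lsc} also shows that $\Sigma_n\subset U$ for large $n$. Each point of $\Sigma_n$ is a minimum of $\T_n$, so Theorem \ref{thm:main}(i) applies to it. Hence $\ff_n\in\mathcal O$.

For the last claim, suppose that $\zeta(./\lambda_n)u^1[0]\notin\mathcal O$ for a sequence $\lambda_n\to\infty$. For large $n$, finite speed of propagation gives $\T_n(0)=1$. So there are points $x_n\in\Sigma_n$ with $\T_n(x_n)\leq1$ at which \eqref{eq:conv} fails. Translate $x_n$ to the origin. Along a subsequence, the data then converge in $H^1_{\mathrm{loc}}\times L^2_{\mathrm{loc}}$ to $\vartheta u^1[0]$ for some $\vartheta\in[0,1]$.

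If $\vartheta<1$, choose $T'>1$ with $\vartheta\leq(T')^{-m}$. By ODE comparison, the limiting solution lies between $0$ and $u^{T'}$, so it exists beyond $t=1$. By Lemma \ref{lem:max}(c), this contradicts $\T_n(x_n)\leq1$. Hence $\vartheta=1$. But then Theorem \ref{thm:main}(i) gives \eqref{eq:conv} at $x_n$ for large $n$, which is again a contradiction.
\end{proof}

\end{document}
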